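\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newcommand{\Ho}{H\"older}
\newcommand{\Te}{Teichm\"uller}
\newcommand{\R}{{\bf R}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\T}{{\bf T}}
\newcommand{\Teich}{{\rm Teich}}
\newcommand{\diam}{\mathop{\rm diam}}
\newcommand{\head}[1]{\medskip\noindent{\bf #1}}
\newcommand{\done}{\hfill$\Box$\medskip}

\begin{document}

\begin{center}
{\bf The \Te\ space of a non-elementary Anosov action is trivial}\\
\bigskip
Claude. Autonomous unpublished manuscript
\end{center}

\section{Introduction}

A group $\Gamma$ of diffeomorphisms of a closed manifold $M$ is an {\em Anosov action} if it contains an Anosov diffeomorphism. Suppose that a homeomorphism $h$ conjugates $\Gamma$ to a second group of diffeomorphisms. When $\Gamma$ is cyclic, $h$ is as a rule not differentiable, and already on $\T^2$ the invariant smooth structures form an infinite dimensional \Te\ space \cite{C1}. Cawley \cite{C2} showed that $h$ is $C^1$ when $\Gamma\subset SL(2,\Z)$ has two hyperbolic elements with no common eigenline, provided that the second action is $C^{1+\alpha}$ and that hyperbolic elements remain Anosov. Gorodnik, Hitchman and Spatzier \cite{GHS}, following Hitchman's thesis, treated Zariski dense subgroups of $SL(d,\Z)$ and other affine actions, not necessarily Anosov, when the second action is $C^\infty$ and $C^1$ close to the first. There are global theorems for higher rank abelian groups and lattices \cite{RW}, \cite{BRW}, and for some solvable groups \cite{HX}. In all of these rigidity theorems one of the two actions is affine. Other results derive smoothness from an assumed agreement of periodic data or of Lyapunov exponents \cite{L}, \cite{GR}, \cite{BS}.

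We show here that no affine model is needed. Call an Anosov action {\em elementary} if at every $x\in M$ there is a rank one endomorphism of $T_xM$ preserving the stable and unstable subspaces $E^s_\gamma(x)$, $E^u_\gamma(x)$ of all Anosov elements $\gamma\in\Gamma$. On $\T^2$ this means that all Anosov elements have the same pair of foliations, and it forces $\Gamma$ to be virtually solvable (Section 7).

\begin{thm}
Let $r>1$ be a non-integer or $\infty$, and let $\Gamma$ be a non-elementary $C^r$ Anosov action on $\T^2$. Then every homeomorphism which conjugates $\Gamma$ to a group of $C^r$ diffeomorphisms is a $C^r$ diffeomorphism.
\end{thm}

\head{Remark.} This removes from Cawley's theorem both the linearity of the first action and the hyperbolicity of the second. Neither action need preserve a measure.

\medskip
With hyperbolicity of the second action, which is part of the definition of the \Te\ space, we can treat every dimension. Call the action {\em spanning} if at every $x$, however one chooses one of $E^s_\gamma(x)$, $E^u_\gamma(x)$ for each Anosov element $\gamma$, the chosen subspaces span $T_xM$. Markings and the classes $C^{1,\omega}$ are defined in Section 2.

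\begin{thm}
Let $\Gamma$ be an action on a closed manifold, containing a transitive Anosov diffeomorphism.

{\rm (a)} If $\Gamma$ is $C^\infty$ and non-elementary, then $\Teich^\infty(\Gamma)$ is trivial, and every $C^\infty$ Anosov marking is a $C^\infty$ diffeomorphism.

{\rm (b)} If $\Gamma$ is spanning and $C^{1,\omega}$, where $\omega$ is a Dini modulus, then $\Teich^{1,\omega}(\Gamma)$ is trivial. If $\Gamma$ is spanning and $C^r$, with $r>1$ a non-integer, then every $C^r$ Anosov marking is a $C^r$ diffeomorphism.
\end{thm}

\head{Remark.} Transitivity is automatic on tori and infranilmanifolds. Being non-elementary and being spanning are both $C^1$ open conditions. Cawley's groups are spanning. So is every strongly irreducible $\Gamma\subset GL(d,\Z)$ with a hyperbolic element, because the joint eigenspaces of the transposed stable projections would be finitely many proper subspaces permuted by $\Gamma$.

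\medskip
The next two theorems give the exact limits of Cawley's theorem, in the group and in the regularity.

\begin{thm}
Let $\Gamma$ be a $C^r$ Anosov action on $\T^2$, $2\le r\le\infty$. Then $\Teich^r(\Gamma)$ is trivial if and only if $\Gamma$ is not virtually cyclic.
\end{thm}

\begin{thm}
Let $\Gamma\subset GL(d,\Z)$ be spanning, for instance $\Gamma=SL(2,\Z)$, and let $\omega$ be a modulus. Then $\Teich^{1,\omega}(\Gamma)$ is trivial if and only if $\int_0^1\omega(t)\,dt/t<\infty$. In particular $\Teich^1(\Gamma)$ is not trivial.
\end{thm}

We do not know whether Theorem 2(a) holds in dimension three or more without hyperbolicity of the second action.

\section{Markings of an Anosov action}

Manifolds are closed and connected. Let $\Gamma$ be a $C^r$ Anosov action on $M$. A {\em $C^r$ marking} is a homeomorphism $h:M\to N$ such that $\gamma'=h\gamma h^{-1}$ is a $C^r$ diffeomorphism for every $\gamma\in\Gamma$. It is an {\em Anosov marking} if $\gamma'$ is Anosov whenever $\gamma$ is. Following \cite{C2}, $\Teich^r(\Gamma)$ is the set of Anosov markings, with $h_1$ and $h_2$ identified if $h_2h_1^{-1}$ is a $C^1$ diffeomorphism.

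A {\em modulus} is a continuous, increasing, concave function $\omega$ with $\omega(0)=0$. It is {\em Dini} if $\int_0^1\omega(t)\,dt/t<\infty$. A map is $C^{1,\omega}$ if its derivative has modulus of continuity $O(\omega)$, and $\Teich^{1,\omega}$ is defined accordingly.

Let a bar interchange the symbols $s$ and $u$. A rank one map $e\otimes\xi$ preserves both $E^s$ and $E^u$ exactly when $e\in E^\sigma$ and $\xi|E^{\bar\sigma}=0$ for some $\sigma\in\{s,u\}$. This is a closed condition on unit vectors and covectors. By compactness, $\Gamma$ is non-elementary if and only if there are Anosov elements $\gamma_1,\dots,\gamma_n$ and a nonempty open set of points $x$ at which, for every $\sigma\in\{s,u\}^n$,
\begin{equation}\label{ne}
\bigcap_i E^{\sigma_i}_{\gamma_i}(x)=0\qquad\mbox{or}\qquad \sum_i E^{\bar\sigma_i}_{\gamma_i}(x)=T_xM .
\end{equation}
Likewise $\Gamma$ is spanning if and only if, for some finite family, the second alternative holds for all $x$ and $\sigma$.

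We use the basic theory of Anosov diffeomorphisms freely \cite{KH}, \cite{Bo}, \cite{HPS}. A conjugacy between two of them is \Ho\ and preserves local stable and unstable leaves. In class $C^r$, $r>1$, the leaves are uniformly $C^r$ and the distributions are \Ho. In class $C^{1,\omega}$, contraction of the invariant cones bounds the variation of the distributions over distance $t$ by a multiple of $\sum_{j<n}\theta^j\omega(L^jt)+\theta^n$, where $\theta<1<L$. Taking $L^n$ near $t^{-1/2}$ gives the modulus $\omega(\sqrt t)+t^a$ for some $a>0$.

Write $\Delta_vu(x)=u(x+v)-u(x)$, and let $\Omega_m(t)=\sup_{|v|\le t}\|\Delta_v^mu\|_\infty$. The following facts about a continuous function $u$ hold locally on $\R^d$; see \cite[Ch.~5]{BeS}, \cite{Tr} for the first two.

\medskip\noindent
(F1) If $\Omega_m(t)=O(t^p)$, with $0<p<m$ a non-integer, then $u$ is $C^p$.

\medskip\noindent
(F2) (Marchaud) For $m\ge2$, $\Omega_1(\delta)\le C\delta\,(\|u\|_\infty+\int_\delta^1\Omega_m(t)t^{-2}dt)$. If the integral converges at $0$, then $u$ is $C^1$.

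\medskip\noindent
(F3) (Journ\'e \cite{J}; see also \cite[\S3.3]{KN}) If $p$ is a non-integer and $u$ is uniformly $C^p$ along two transverse continuous foliations with uniformly $C^p$ leaves, then $u$ is $C^p$.

\section{The main argument}

We deduce Theorems 1 and 2 from one proposition and three lemmas, which are proved in Sections 4--6.

Suppose that $\gamma_1,\dots,\gamma_n$ and $\gamma_1',\dots,\gamma_n'$ are Anosov. Call $x\in M$ {\em elliptic} if for every $\sigma\in\{s,u\}^n$
\begin{equation}\label{ell}
\bigcap_i E^{\sigma_i}_{\gamma_i'}(hx)=0\qquad\mbox{or}\qquad \sum_i E^{\bar\sigma_i}_{\gamma_i}(x)=T_xM .
\end{equation}
The elliptic points form an open set.

\begin{prop}
{\rm (i)} If the $\gamma_i$, $\gamma_i'$ are $C^r$, with $r>1$ a non-integer or $\infty$, then $h$ is $C^r$ on the set of elliptic points.

{\rm (ii)} If they are $C^{1,\omega}$ with $\omega$ Dini, and all points are elliptic, then $h$ is $C^1$.
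\end{prop}

This is in the spirit of the topological rigidity of smooth webs \cite{DJ} and of Journ\'e's lemma. It needs no transverse regularity of the foliations, which is why it applies in every dimension.

In the next two lemmas $f$ is a transitive Anosov diffeomorphism, and the diffeomorphism $f'=hfh^{-1}$ is {\em not} assumed Anosov.

\begin{lem}
Let $f,f'$ be $C^p$, with $p>1$ a non-integer. Suppose that for some $n\ge1$
\begin{equation}\label{bunch}
\max_x\ \|Df'^n(hx)\|\,\|Df^{-n}|E^u_f(f^nx)\|^p<1 .
\end{equation}
If $h$ is $C^p$ on a nonempty open subset of one unstable leaf of $f$, then $h$ is uniformly $C^p$ along all unstable leaves.
\end{lem}

\begin{lem}
If $f,f'$ are $C^{1,\omega}$ with $\omega$ Dini, and $h$ is $C^1$, then $h$ is a diffeomorphism.
\end{lem}

\head{Proof of Theorem 2.} In case (b) all points are elliptic for a suitable finite family, so Proposition 1 and Lemma 2 apply.

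In case (a) choose $\gamma_i$ and an open set $U$ on which (\ref{ne}) holds. The dimensions of the spaces $I_\sigma=\bigcap_iE^{\sigma_i}_{\gamma_i'}$ are upper semicontinuous. After shrinking $U$ they are constant on $hU$, and there the $I_\sigma$ are continuous subbundles. Suppose $I_\sigma\ne0$, and let $x\in U$. By Peano's theorem there is a $C^1$ arc through $hx$ tangent to $I_\sigma$. An arc tangent to a stable distribution is contracted exponentially, so it lies in a stable leaf. Hence the preimage of a short such arc lies in all the local leaves $W^{\sigma_i}_{\gamma_i}(x)$. A limit of its secant directions at $x$ is a nonzero vector of $\bigcap_i E^{\sigma_i}_{\gamma_i}(x)$. The second alternative of (\ref{ne}) must then hold for this $\sigma$. Thus every point of $U$ is elliptic, and $h$ is $C^\infty$ on $U$.

Let $f\in\Gamma$ be a transitive Anosov element. Condition (\ref{bunch}) holds for $f$ and for $f^{-1}$ when $p$ is large. By Lemma 1 and (F3), $h$ is $C^\infty$, and by Lemma 2 it is a diffeomorphism. \done

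Now let $\Gamma$ and $h$ be as in Theorem 1. Fix an Anosov element $f$. A rank one endomorphism of the plane has at most two invariant lines, and any two lines are invariant under a rank one projection. So non-elementarity provides an Anosov element $g$ with
\begin{equation}\label{three}
E^s_f,\quad E^u_f,\quad E^s_g\quad\mbox{pairwise distinct on some open set.}
\end{equation}
For an ergodic measure $\mu$ of $\gamma$, let $\lambda(\gamma,\mu)$ be the top Lyapunov exponent, and let $\lambda'(\gamma,\mu)$ be that of $(\gamma',h_*\mu)$.

\begin{lem}
$\lambda'(f,\mu)\le\lambda(f,\mu)$ for every ergodic measure $\mu$ of $f$.
\end{lem}

\head{Proof of Theorem 1.} Let $p>1$. The continuous functions
\[
a_n(x)=\log\|Df'^n(hx)\|-p\log\|Df^n|E^u_f(x)\|
\]
form a subadditive sequence. By Lemma 3 their growth rate for each ergodic $\mu$ is at most $(1-p)\lambda(f,\mu)$, which is negative and bounded away from zero. The growth rate of $\max a_n$ is the supremum of these rates \cite{Sc}. Therefore (\ref{bunch}) holds for every $p>1$.

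We obtain smoothness on one leaf by de la Llave's method \cite{L}. Let $\mu_f$ be the SRB measure of $f$. Its entropy is $\lambda(f,\mu_f)>0$. By Ruelle's inequality and Lemma 3, $h_*\mu_f$ is hyperbolic and its entropy equals its positive exponent. Such a measure has absolutely continuous conditional measures on unstable manifolds, with positive \Ho\ densities given by the usual product of unstable Jacobians (\cite{Le}, \cite{LY}; see \cite{Br} for class $C^{1+\alpha}$). These unstable manifolds are the images under $h$ of unstable leaves of $f$ (see Section 6), and $h$ carries conditional measures to conditional measures. Comparing distribution functions on a typical unstable arc, we find that $h$ is $C^p$ on this arc for some $p>1$.

By Lemma 1, $h$ is uniformly $C^p$ along unstable leaves. The same argument applies to $f^{-1}$. By (F3) and Lemma 2, $h$ is a $C^1$ diffeomorphism. In particular $f'$ is Anosov, and the densities on both sides are $C^{r-1}$ along leaves. We may therefore repeat the argument with any finite non-integer $p\in(1,r]$. \done

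\section{The conjugacy is smooth at elliptic points}

We prove Proposition 1, beginning with a statement about constant coefficients. For $1\le i\le n$ let $\R^d=S_i^s\oplus S_i^u$, and let $P_i^s$, $P_i^u$ be complementary projections of $\R^d$. Assume that for each $\sigma\in\{s,u\}^n$, either the ranges of the $P_i^{\sigma_i}$ have zero intersection, or the $S_i^{\bar\sigma_i}$ span $\R^d$.

\begin{lem}
For $m\ge1$ there is a constant $C$, locally uniform in these data, with the following property. Suppose that $u:B(0,C\delta)\to\R^d$ satisfies
\[
|P_i^\sigma\Delta_w^mu|\le\eta\qquad\mbox{for all } i,\ \sigma\in\{s,u\},\ w\in S_i^{\bar\sigma},
\]
wherever the difference is defined. Then $|\Delta_v^{3mn}u(0)|\le C\eta$ for $|v|\le\delta$.
\end{lem}

\head{Proof.} Write $\equiv$ for equality up to $O(\eta)$. Translations, differences and a constant matrix all commute, and $\Delta_{v+w}$ is the sum of $\Delta_v$ and a translate of $\Delta_w$. Decompose $v=v_i^s+v_i^u$ in the $i$th splitting. The binomial theorem gives
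\[
\Delta_v^{2m}=D_i^s+D_i^u ,
\]
where $D_i^\sigma$ is $\Delta^m_{v_i^\sigma}$ times a bounded combination of translations of size $O(\delta)$. Hence
\[
\Delta_v^{2mn}u=\sum_{\sigma\in\{s,u\}^n}u_\sigma,\qquad u_\sigma=D_1^{\sigma_1}\cdots D_n^{\sigma_n}u ,
\]
and $P_i^{\bar\sigma_i}u_\sigma\equiv0$ for every $i$. If the ranges of the $P_i^{\sigma_i}$ have zero intersection, this gives $u_\sigma\equiv0$.

Otherwise write $v=\sum w_i$ with $w_i\in S_i^{\bar\sigma_i}$ and $|w_i|=O(\delta)$. Then $\Delta_{w_i}^mu_\sigma\equiv P_i^{\sigma_i}\Delta_{w_i}^mu_\sigma\equiv0$. Every term in the expansion of $\Delta_v^{mn}$ contains some $\Delta_{w_i}^m$ as a factor, so $\Delta_v^{mn}u_\sigma\equiv0$. Now sum over $\sigma$. \done

\head{Proof of Proposition 1(i).} We may assume $r$ finite. Work in charts about an elliptic point and its image; all estimates are uniform for $x$ near that point. Let $\beta\in(0,1)$ be a \Ho\ exponent for $h$ and for all the distributions, and fix an integer $m>r$. Suppose that $h$ is $C^p$ on the elliptic set, where $p\in[\beta,r)$ is a non-integer. We claim that
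\begin{equation}\label{gain}
|\Delta_v^{3mn}h(x)|=O(\delta^{p+\beta^2}+\delta^r),\qquad |v|\le\delta .
\end{equation}
By (F1), finitely many applications of this lead from $p=\beta$ to $p=r$.

Put $S_i^\sigma=E^\sigma_{\gamma_i}(x)$, and let $P_i^\sigma$ be the projections given by the splitting of $\gamma_i'$ at $hx$. Fix $i$ and drop it from the notation. Write $h=T+R$, where $T$ is the Taylor polynomial of $h$ at $x$ of degree $\lfloor p\rfloor$. Within distance $O(\delta)$ of $x$,
\begin{equation}\label{rem}
|R|=O(\delta^p),\qquad |R(z)-R(z')|=O(\delta^{p-\beta}|z-z'|^\beta).
\end{equation}
Let $|z-x|=O(\delta)$, and let $w\in S^s$ with $|w|=O(\delta)$. The local stable leaf of $z$ is a graph over $z+S^s$. Let $c(t)$ be its point over $z+tw$, for $0\le t\le m$. Then $c(t)$ is a uniformly $C^r$ function of $tw$, and $c(t)=z+tw+O(\delta^{1+\beta})$.

The local stable leaf of $hz$ is the zero set of a uniformly $C^r$ map $\Phi(y)=P^uy-G(P^sy)$. Within distance $O(\delta^\beta)$ of $hx$ we have $D\Phi=P^u+O(\delta^{\beta^2})$. Since $h$ preserves leaves, (\ref{rem}) gives
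\begin{align*}
0=\Phi(h(c(t)))&=\Phi(T(c(t)))+P^uR(c(t))+O(\delta^{p+\beta^2})\\
&=\Phi(T(c(t)))+P^uR(z+tw)+O(\delta^{p+\beta^2}).
\end{align*}
Take the $m$th difference over $t=0,1,\dots,m$. The first term is a uniformly $C^r$ function of $tw$, so it contributes $O(\delta^r)$. Also $\Delta_w^mT=0$. Thus $P^u\Delta_w^mh(z)=O(\delta^{p+\beta^2}+\delta^r)$. The same holds with $s$ and $u$ interchanged, and Lemma 4 yields (\ref{gain}). \done

\head{Proof of Proposition 1(ii).} Let $\kappa$ be the modulus of continuity of $h$. It is subadditive, and $\kappa(t)=O(t^\beta)$ for some $\beta\in(0,1)$. Put $\varpi(t)=\omega(t^a)+t^a$, which satisfies the Dini condition. If $a$ is small, all the distributions vary by $O(\varpi(\delta))$ over distance $O(\delta^\beta)$.

Use the notation above, in a finite atlas, with $m=1$. Now $c(1)=z+w+O(\delta\varpi(\delta))$, while $hz$ and $h(c(1))$ lie on a graph of slope $O(\varpi(\delta))$. Therefore
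\[
|P^u\Delta_wh(z)|=O(e(\delta)),\qquad e(\delta)=\kappa(\delta\varpi(\delta))+\varpi(\delta)\kappa(\delta).
\]
Lemma 4 gives $\Omega_{3n}=O(e)$ for $h$, and by (F2)
\[
\kappa(\delta)\le C\delta\Big(1+\int_\delta^1e(t)t^{-2}dt\Big).
\]
For $\epsilon>0$ let $A_\epsilon=\sup_{0<\delta\le1}\kappa(\delta)/(\delta+\epsilon\delta^\beta)$, which is finite. For small $t$ we have $e(t)\le2A_\epsilon(t\varpi(t)+\epsilon t^\beta\varpi(t)^\beta)$. Splitting the integral at a small number $t_0$, we obtain
\[
\kappa(\delta)\le C(t_0)\,\delta+C'A_\epsilon\Big(\delta\int_0^{t_0}\varpi(t)\frac{dt}t+\epsilon\delta^\beta\varpi(t_0)^\beta\Big),
\]
with $C'$ independent of $t_0$ and $\epsilon$. For a suitable $t_0$, independent of $\epsilon$, this gives $A_\epsilon\le C(t_0)+A_\epsilon/2$. Letting $\epsilon\to0$ shows that $h$ is Lipschitz. Then $e(t)=O(t\varpi(t))$, and $h$ is $C^1$ by (F2). \done

\section{Smoothness spreads from one leaf}

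For two uniformly hyperbolic surface maps, propagation of smoothness of a conjugacy is due to Ferreira and Pinto \cite{FP}. We use an inequality of Lasota--Yorke type, which follows from the usual tame estimate for compositions.

\head{Proof of Lemma 1.} Embed $N$ in a Euclidean space. The expression in (\ref{bunch}) is submultiplicative. After replacing $f$ by a power, which is still transitive, we may assume that for $n=1$ it is less than $1/8$ in the induced metric, and that $\|Df^{-1}|E^u\|<1/2$. Using the normal projection, extend $f'$ to a compactly supported $C^p$ map $\Psi$ of the Euclidean space with $\|D\Psi\|=\|Df'\|$ on $N$.

Choose a continuous family of uniformly $C^p$ parametrizations $\chi_x$ of the local unstable leaves by the balls of radius $\rho$ in $E^u(x)$, with $\chi_x(0)=x$ and $D\chi_x(0)$ the inclusion. Put $H_x=h\circ\chi_x$. For small $\rho$, the map $\psi_x=\chi_x^{-1}f^{-1}\chi_{fx}$ sends the ball into the ball, and
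\[
H_{fx}=\Psi\circ H_x\circ\psi_x .
\]
The oscillation of every $H_x$ is at most a number $\theta=\theta(\rho)$ which tends to $0$ with $\rho$.

Let $[H]_t$ denote the supremum of $\|D^tH\|$ if $t$ is an integer, and the \Ho\ seminorm of order $t$ otherwise. Suppose that $H=H_x$ is $C^p$, and put $Y=[H]_p+\theta\rho^{-p}$. The interpolation inequalities on a ball give
\begin{equation}\label{interp}
[H]_t\le C\theta^{1-t/p}\,Y^{t/p},\qquad 0<t\le p,
\end{equation}
where by scaling $C$ does not depend on $\rho$.

Write $p=\ell+\alpha$ with $\ell=\lfloor p\rfloor$. By the chain rule, $D^\ell H_{fx}$ is a sum of products of a factor $D^j\Psi\circ H\circ\psi_x$, of $j$ factors $D^{t_i}H\circ\psi_x$ with $\sum t_i\le\ell$, and of derivatives of $\psi_x$. Estimate the $\alpha$-\Ho\ seminorm of each product one factor at a time; that of the first factor is $O([H]_1^\alpha)$. Exactly one of the resulting terms involves $[H]_p$. It is at most
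\[
\sup\|D\Psi\circ H\|\ \sup\|D\psi_x\|^p\ [H]_p\le\tfrac14[H]_p
\]
for small $\rho$. Each other term is at most a constant, independent of $\rho$, times a monomial $\prod_t[H]_t^{e_t}$. In such a monomial either $\sum te_t\le\ell$, or else $\sum te_t=p$ and $\sum e_t\ge1+\alpha$. So (\ref{interp}) gives
\[
[H_{fx}]_p\le\tfrac14[H_x]_p+C\theta^\alpha Y+C(1+Y)^{\ell/p}.
\]
Fixing $\rho$ small enough, we get $[H_{fx}]_p\le\frac12[H_x]_p+C_1$, with $C_1$ independent of $x$.

The given open subset of a leaf contains a point $x$ with dense forward orbit. For large $j$ the map $H_{f^jx}$ is $C^p$, and hence $\limsup_j[H_{f^jx}]_p\le2C_1$. Every $H_y$ is a uniform limit of a subsequence of these maps, so $[H_y]_p\le2C_1$. \done

\head{Proof of Lemma 2.} Let $J=|\det Dh|$. Then $J\circ f=e^\phi J$, where $\phi=\log|\det Df'|\circ h-\log|\det Df|$ has modulus $O(\omega)$. Since $h$ is onto, $J$ is not identically zero, so it is bounded below on some ball $B$. The Birkhoff sums of $\phi$ over orbit segments which start and end in $B$ are therefore bounded.

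By specification, any orbit segment is shadowed by such a segment with a bounded number of steps deleted at each end. Two segments of length $n$ which shadow each other are at distance $O(\theta^{\min(j,n-j)})$ at time $j$, for some $\theta<1$, and $\sum_j\omega(\theta^j)<\infty$. Hence all Birkhoff sums of $\phi$ are uniformly bounded. So $J$ is bounded below on the dense set $\bigcup_{n\ge0}f^nB$, and thus everywhere. \done

\section{The exponents do not increase}

This section proves Lemma 3, so $M=\T^2$ and $r>1$. The foliations of an Anosov element $\gamma$ are $C^1$ \cite{PR} and have dense leaves. Its SRB measure $\mu_\gamma$ has full support, and its conditional measures on unstable leaves are equivalent to length. Consequently:

\medskip\noindent
$(*)$ If $Z$ has full $\mu_\gamma$ measure, then almost every point of any $C^1$ arc transverse to $E^s_\gamma$ lies on a stable leaf which meets $Z$.

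\medskip
We also use the following fact about a $C^1$ diffeomorphism $\gamma$.

\medskip\noindent
$(**)$ If $q$ is forward generic for an ergodic measure whose top exponent is less than $\lambda$, where $\lambda>0$, then $\max_{0\le j\le n}\diam\gamma^jB(q,e^{-\lambda n})\to0$.

\medskip\noindent
Indeed, choose $m$ and $\lambda_1\in(0,\lambda)$ so that $\frac1m\log\|D\gamma^m\|$ has integral less than $\lambda_1$. Its Birkhoff sums bound $\log\|D\gamma^j\|$ up to a constant. So $\|D\gamma^j\|\le Ce^{\lambda_1j}$ along orbits which have stayed near that of $q$ until time $j$, and $(**)$ follows by induction on $j$.

Call an ergodic measure $\mu$ of an Anosov element $\gamma$ a {\em saddle measure} if $h_*\mu$ has exponents $\lambda'>0>\lambda''$ for $\gamma'$. By Ruelle's inequality this is the case when $\mu$ has positive entropy. We recall Pesin theory for $h_*\mu$ (\cite{BP}, or the supplement of \cite{KH}). For each small $\epsilon$ there are Lyapunov charts along almost every orbit. Their sizes, and the bounds on their distortion, change by a factor at most $e^\epsilon$ at each step. In them $\gamma'$ is $\epsilon$-close in $C^1$ to a diagonal map with entries of modulus $e^{\lambda'}$, $e^{\lambda''}$. Countably many compact {\em blocks}, on which the charts are uniform, exhaust the measure. Through each point $y$ of a block passes a local stable manifold. It is a closed $C^1$ arc which depends continuously on $y$, and its $n$th image has length at most $C_0e^{-\chi n}$, where $\chi=|\lambda''|/2$.

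The preimage under $h$ of this arc is connected and shrinks under iteration of $\gamma$. So it is an arc of $W^s_\gamma(h^{-1}y)$, and by compactness of the block it extends a definite distance on both sides of $h^{-1}y$. Define a {\em Pesin family} to be the set of preimages, under one iterate of $\gamma'$, of the local stable manifolds of one block. There are countably many Pesin families. By recurrence, for $\mu$-almost every $x$, each compact arc of $hW^s_\gamma(x)$ lies in a member of a Pesin family. In particular $hW^s_\gamma(x)$ is the Pesin stable manifold of $hx$.

The next lemma records two standard consequences.

\begin{lem}
Let $\mu$ be a saddle measure for $\gamma$.

{\rm (a)} For $\mu$-almost every $x$ the following holds. Let $\tau$ be a $C^1$ arc issuing transversely from a point of $hW^s_\gamma(x)$, let $0<\lambda<\lambda'(\gamma,\mu)$, and let $\tau_n$ be the initial subarc of length $e^{-\lambda n}$. Then $\diam\gamma'^n\tau_n$ does not tend to $0$.

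{\rm (b)} Given a Pesin family and $\theta>0$, there is $C$ with the following property. If two sufficiently short $C^1$ arcs join the same two members of the family, and all tangents of each arc make angle at least $\theta$ with these members at its endpoints, then the ratio of their lengths is at most $C$.
\end{lem}

\head{Proof.} (a) The orbit of the initial point of $\tau$ approaches that of $hx$ exponentially, so it eventually lies deep inside the charts. By transversality, some image of an initial piece of $\tau$ is tangent to the unstable cone. From then on its width in the charts grows at rate $\lambda'-O(\epsilon)$ until it reaches half the size of the chart, and a subarc keeps this property afterwards. If $\epsilon$ is small and $n$ is large, $\tau_n$ has reached this stage by time $n$. Now let $n$ run through the returns of $hx$ to a fixed block.

(b) After applying a fixed iterate, the members are local stable manifolds of a block. Let $y$ be the center of one of the two, and let $l_1(j)$, $l_2(j)$ be the lengths of the $j$th images of the arcs. Let $n$ be the first time at which one of these lengths exceeds $10C_0e^{-\chi n}$. It is finite as in (a), and it is large when the arcs are short.

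For $j\le n$ both images lie within $O(e^{-\chi j})$ of $\gamma'^jy$, inside the charts. After a bounded number of steps they are tangent to the unstable cone. The derivative contracts this cone projectively and is \Ho. Since $\epsilon$ is small, all tangent lines of the two images at time $j$ therefore differ by $O(e^{-cj})$, for some $c>0$. So the logarithmic expansion rates along them differ by a summable sequence, and $l_1(n)/l_2(n)$ is comparable to $l_1(0)/l_2(0)$. At time $n$ the arcs are nearly straight, and corresponding endpoints are within $C_0e^{-\chi n}$ of each other. Hence $l_1(n)/l_2(n)\in[1/2,2]$. \done

The proof of the next lemma adapts Cawley's factorization of a translation into two holonomies \cite{C2}. In our situation only some leaves are known to have differentiable images, and those images may be tangent.

\begin{lem}
If $f$ and $g$ satisfy {\rm (\ref{three})}, then $\lambda'(g,\mu_g)\le\lambda(g,\mu_g)$.
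\end{lem}

\head{Proof.} Let $x_1,x_2,x_3$ be $C^1$ submersions defining $W^s_f$, $W^u_f$, $W^s_g$ on a small closed rectangle $V$ for the coordinates $(x_1,x_2)$, on which (\ref{three}) holds. Their level sets in $V$ are arcs. To the three foliations we attach the Pesin families of $(f,\mu_f)$, $(f^{-1},\mu_f)$ and $(g,\mu_g)$ respectively. Each family for the $i$th foliation determines the closed set $K_i$ of values $t$ for which $h\{x_i=t\}$ lies in one of its members. Say that a set $K\subset\R$ has {\em no gaps} at $t\in K$ if the longest interval in $(t-\rho,t+\rho)\setminus K$ has length $o(\rho)$.

Let $\nu_i$ be the image of $\mu_f|V$ under $x_i$. The measures $\nu_1$ and $\nu_3$ are absolutely continuous, since $x_1$ and $x_3$ are $C^1$ coordinates on unstable leaves of $f$. The measure $\nu_2$ is locally doubling. Indeed, the strip of width $\rho$ about an unstable arc contains one backward Bowen ball of length $n$, and is covered by boundedly many, where $\|Df^{-n}|E^s_f\|$ is comparable to $1/\rho$. By the Gibbs property its measure is comparable to $\|Df^{-n}|E^u_f\|$, and doubling $\rho$ changes $n$ by a bounded amount.

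A set has no gaps at a density point for length or for a doubling measure. Using $(*)$ for $g$, we conclude that $\mu_f$-almost every interior point $q$ of $V$ has the following properties.
\begin{itemize}
\item For $i=1,2,3$, some $K_i$ contains $x_i(q)$ and has no gaps there.
\item The curves $hW^s_f(q)$ and $hW^u_f(q)$ are transverse at $hq$.
\item The point $q$ is forward generic for $(g,\mu_g)$, and Lemma 5(a) applies to $hW^s_g(q)$.
\end{itemize}
Fix such a $q$. The curve $hW^s_g(q)$ is transverse at $hq$ to at least one of the other two; let $j\in\{1,2\}$ be its index. Let $a,b$ be the remaining two indices in $\{1,2,3\}$. Thus curve $j$ is transverse to both curve $a$ and curve $b$. After affine changes of the $x_i$, we have $x_i(q)=0$ and $dx_b=dx_a+dx_j$ at $q$. Put $L_t=\{x_j=t\}$, and for an interval $I$ near $0$ put
\[
l(I)=\mbox{length of }h(L_0\cap\{x_a\in I\}).
\]
Near $hq$ the curves $hL_t$, $t\in K_j$, are uniformly transverse to the families $a$ and $b$, by continuity of Pesin families. Let $C$ be the resulting constant in Lemma 5(b).

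Fix an integer $m\ge2$. Let $\rho$ be small, and let $I\subset[0,\rho]$ have length $\rho/2m$. Enlarge $I$ by $o(\rho)$ to an interval $\tilde I$ with endpoints in $K_a$. Choose $t\in K_j$ so that $\tilde I+t$ is within $o(\rho)$ of $[\rho/4m,3\rho/4m]$. On $L_t\cap\{x_a\in\tilde I\}$ we have $x_b=x_a+t+o(\rho)$. So this arc lies in $L_t\cap\{x_b\in J\}$, for an interval $J$ with endpoints in $K_b$ which is also within $o(\rho)$ of $[\rho/4m,3\rho/4m]$. Finally, $L_0\cap\{x_b\in J\}$ lies in $L_0\cap\{0\le x_a\le\rho/m\}$.

Apply Lemma 5(b) to family $a$, passing from $L_0$ to $L_t$, and then to family $b$, passing back. This gives $l(I)\le C^2l([0,\rho/m])$. Summing over $2m$ intervals $I$,
\[
l([0,\rho])\le2C^2m\ l([0,\rho/m])\qquad\mbox{for all }\rho\le\rho_0(m).
\]
The constant $C$ does not depend on $m$. Iterating this inequality with $m$ large, we find for every $\epsilon>0$ that $l([0,\rho])\ge\rho^{1+\epsilon}$ for all small $\rho$.

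Let $\lambda>\lambda(g,\mu_g)$. By $(**)$ the image under $g^n$ of $L_0\cap\{0\le x_a\le e^{-\lambda n}\}$ has diameter tending to $0$. So the same is true of the image under $g'^n$ of the initial subarc of $h(L_0\cap\{x_a\ge0\})$ of length $e^{-(1+\epsilon)\lambda n}$. By Lemma 5(a), $(1+\epsilon)\lambda\ge\lambda'(g,\mu_g)$. \done

\head{Proof of Lemma 3.} Choose a periodic point of $f$, of period $m$, at which (\ref{three}) holds. Put $g_1=g$ and $g_2=f^mgf^{-m}$. At that point $Df^m$ preserves only the lines $E^s_f$ and $E^u_f$. Hence $E^s_f$, $E^s_{g_1}$, $E^s_{g_2}$ are pairwise distinct on a neighborhood $V'$ of it. By Lemma 6 and conjugacy, $\lambda'(g_i,\mu_{g_i})\le\lambda(g_i,\mu_{g_i})=:\lambda_0$ for $i=1,2$.

Every stable leaf of $f$ meets $V'$. By $(*)$ it therefore contains a point $q\in V'$ which is forward generic for both $(g_1,\mu_{g_1})$ and $(g_2,\mu_{g_2})$. Let $hz\in B(hq,e^{-(\lambda_0+\epsilon)n})$, with $n$ large. By $(**)$ applied to $g_i'$, the $g_i$-orbits of $z$ and $q$ stay close for $n$ steps. So $z$ lies within $e^{-(\lambda_0-\epsilon)n}$ of the local leaf $W^s_{g_i}(q)$, for $i=1,2$. These two leaves are transverse. It follows that for every $\epsilon>0$ and all small $\rho$,
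\begin{equation}\label{ball}
h^{-1}B(hq,\rho)\subset B(q,\rho^{1-\epsilon}).
\end{equation}

Suppose first that $\mu$ is a saddle measure for $f$. Take $q$ as above on the stable leaf of a $\mu$-typical point; it is then forward generic for $(f,\mu)$. If $\lambda>\lambda(f,\mu)$, then (\ref{ball}) and $(**)$ show that $\diam f'^nB(hq,e^{-\lambda n})\to0$. By Lemma 5(a), $\lambda\ge\lambda'(f,\mu)$. This proves Lemma 3 for saddle measures.

In particular, ergodic measures of positive entropy satisfy
\[
\int\log|\det Df'|\circ h\ d\mu\ \le\ \int\log\|Df|E^u_f\|\ d\mu .
\]
They are dense among invariant measures \cite{Si}, so the inequality holds for every $\mu$. If $\mu$ is ergodic and not a saddle measure, then either $\lambda'(f,\mu)\le0$, or both exponents of $h_*\mu$ are nonnegative and $\lambda'(f,\mu)$ is at most the left side. In both cases $\lambda'(f,\mu)\le\lambda(f,\mu)$. \done

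\section{Elementary actions on $\T^2$ are topologically affine}

We prove Theorem 3. A virtually cyclic action is elementary, so by Theorem 1 only elementary actions need be considered.

Let $\phi$ be a homeomorphism conjugating an Anosov element $f$ to a hyperbolic matrix $A$ (Franks; see \cite{KH}). The conjugates of $f$ have the same pair of lines as $f$ at each point. Since $\T^2$ is connected, every element of $\phi\Gamma\phi^{-1}$ permutes the two linear foliations of $A$. Write a lift of such an element as $B+u$, with $B\in GL(2,\Z)$ and $u$ periodic. As $u$ is bounded, $B$ permutes the eigenlines of $A$. Each eigencoordinate of $u$ is then constant along the leaves of a minimal foliation, so $u$ is constant.

Thus $\phi\Gamma\phi^{-1}$ is affine, and its linear part contains $\langle A\rangle$ with finite index. Let $T$ be its group of translations. Then $\Gamma$ is virtually solvable, and it is virtually cyclic exactly when $T$ is finite.

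\head{Proof of Theorem 3 when $T$ is infinite.} We show that $\phi$ is a $C^1$ diffeomorphism. The same then holds for $\phi h^{-1}$, where $h$ is any Anosov marking, and hence for $h$. Circle diffeomorphisms are used in a similar way in \cite{HX} and \cite{Gu}.

The unstable leaves of $f$ carry $C^2$ affine structures, varying continuously, for which $f$ is affine \cite{KL}. It is enough to show that $\phi$ is affine on every unstable leaf. For then, by symmetry, $\phi$ has continuous nonzero derivatives along both of the $C^1$ foliations.

For $v\in\T^2$ put $\tau_v(x)=\phi^{-1}(\phi(x)+v)$. Let $S$ be the set of $v$ such that $\tau_v$ is affine on all unstable leaves. It is a closed $A$-invariant subgroup, so it is finite or all of $\T^2$. In the latter case the $\tau_v$ with $v\in W^u_A(0)$ act on each leaf as a one parameter group of affine maps without fixed points. These are translations, so $\phi$ is affine on leaves.

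Suppose that $S$ is finite. For $t\in T$ let $n(t)$ be the maximum over $x$ of $|\tau_t''/\tau_t'|$, computed in affine parameters of unit speed at $x$ and $\tau_tx$. Since $\tau_{A^jt}=f^j\tau_tf^{-j}$, the numbers $n(A^jt)$ decay exponentially as $j\to+\infty$. So all limit points of $A^jt$ lie in $S$, and $|S|t\in W^s_A(0)$. As $T$ is infinite, it contains some $t\ne0$ in $W^s_A(0)$.

Every $v\in W^s_A(0)$ is a sum $\sum_{j\ge0}m_jA^jt$ with bounded integers $m_j$. On unstable leaves, $\tau_{A^jt}$ is a stable holonomy over an exponentially short distance, so its derivative is exponentially close to $1$. Together with the decay of $n(A^jt)$ and the chain rule, this shows that the partial compositions converge in $C^2$ on leaves. Hence $\tau_v$ is a $C^2$ diffeomorphism on each unstable leaf.

In particular the homoclinic group $W^s_A(0)\cap W^u_A(0)\cong\Z^2$ acts on the leaf $\phi^{-1}W^u_A(0)$ by $C^2$ diffeomorphisms. The map $\phi$ conjugates its generators to two translations whose ratio is a quadratic irrational. Dividing by one generator, we obtain a $C^2$ circle diffeomorphism with rotation number of bounded type. Its conjugacy to a rotation is absolutely continuous \cite{KO}. So $\phi$ has a finite nonzero derivative along the leaf at some point $z$. Rescaling by $f^j$ shows that $\phi$ is affine on the leaf through any limit point of $f^jz$. That leaf is dense, so $\phi$ is affine on all leaves. \done

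\head{Proof of Theorem 3 when $T$ is finite.} Let $\Gamma_0$ be the subgroup preserving each foliation, and let $K$ be the finite normal subgroup with linear parts $\pm I$. Then $\Gamma_0=K\rtimes\langle\gamma\rangle$ with $\gamma$ Anosov. If $\Gamma\ne\Gamma_0$, then $\Gamma/K$ is infinite dihedral. In that case $\Gamma=K_1*_KK_2$, and we may take $\gamma=a_1a_2$ with $a_i\in K_i\setminus K$.

There is a finite $\Gamma_0$-orbit $O$ which is disjoint from $a_2O$ in the dihedral case. Indeed, in the affine model the orbit of $0$ is finite, so the translation parts are rational with bounded denominators. Choose a large prime $\ell$ modulo which $A$ has two distinct eigenvalues, and take the orbit of a point of order $\ell$ in one eigenline. On $\ell$-primary components, $\Gamma_0$ preserves the two eigenlines and $a_2$ interchanges them.

Let $\psi$ be a $C^r$ diffeomorphism, $C^1$ close to the identity and supported near $O$, which commutes with $K$ and fixes each point of $O$ with derivative $(1+\epsilon)I$. It can be taken radial in charts linearizing the stabilizers in $K$. If $\Gamma=\Gamma_0$, define a new action by keeping $K$ and replacing $\gamma$ by $\gamma\psi$. Otherwise keep $K_1$ and replace each $a\in K_2$ by $\psi^{-1}a\psi$. In both cases $\gamma'=\gamma\psi$ near $O$.

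Choose $m\ge1$ with $\langle\gamma^m\rangle$ normal. By structural stability a unique $h$ near the identity conjugates $\gamma^m$ to $\gamma'^m$. For each of finitely many generators $a$, the map $a'ha^{-1}$ is another such conjugacy, so it equals $h$. Every Anosov element has a power in $\langle\gamma^m\rangle$, so $h$ is an Anosov marking. It fixes $O$ pointwise, and the multipliers along $O$ have changed. Hence it is not a diffeomorphism. \done

\head{Remark.} Theorem 3 fails for $1<r<2$. Take a $C^\infty$ map $f$, not smoothly conjugate to $A$, but so close to $A$ that its foliations are $C^r$ \cite{HPS}. For homoclinic $v$ the map $\tau_v$ is locally a product of two holonomies, so it is $C^r$. These maps and $f$ generate a group which is not virtually cyclic, and $\phi$ is a nontrivial marking of it.

\section{The Dini condition is necessary}

One half of Theorem 4 is contained in Theorem 2(b). For the other, suppose that $\omega$ is not Dini.

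Convolving $\omega(e^{-t})$ with a bump function gives a smooth function $a(t)$ comparable to it, with $|a'|=O(a)$. Cut it off so that it vanishes for $t\le t_0$ and is unchanged for $t\ge t_0+1$, where $t_0\ge1$ is so large that $0\le a\le1/2$. Put $\psi(t)=\int_{t_0}^ta$. Then $\psi(t)\to\infty$. Near $0\in\T^d$ write $x=e^{-t}u$ with $|u|=1$, and set
\[
h(x)=e^{\psi(t)}x,\qquad h(0)=0 .
\]
Extend $h$ by the identity and $\psi$ by zero. The map $h$ sends $t$ to $t-\psi(t)$, so it is a homeomorphism, and a diffeomorphism away from $0$. It is not Lipschitz. We show that it is a $C^{1,\omega}$ Anosov marking.

Let $B\in\Gamma$, $B'=hBh^{-1}$ and $y=h(x)$. Near $0$,
\[
B'(y)=e^{\theta}By,\qquad \theta=\psi(t-\log|Bu|)-\psi(t).
\]
In the coordinates $(\log|y|,u)$, the function $\theta$ and its first two derivatives are $O(a(t))$. This is $O(\omega(|y|))$, since $|x|\le|y|$. Hence
\[
\|DB'(y)-B\|=O(\omega(|y|)),\qquad \|D^2B'(y)\|=O(\omega(|y|)/|y|).
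\]
It follows that $\|DB'(y)-DB'(z)\|=O(\omega(|y-z|))$: use the first estimate if $|y-z|\ge|y|/2$, and otherwise use the second together with the concavity of $\omega$. So $B'$ is $C^{1,\omega}$, and so is its inverse.

Away from $0$ we have $Dh=e^\psi L$, where $L=I-a(t)\,u\otimes u$. With $L(0)=I$ this is a continuous field of invertible matrices on $\T^d$, and
\[
DB'(hx)=e^{\theta(x)}L(Bx)\,B\,L(x)^{-1}.
\]
Here $\theta=\psi\circ B-\psi$ extends continuously by $\theta(0)=0$. By Poincar\'e recurrence $\theta$ has integral zero for every ergodic measure of $B$, so its Birkhoff averages tend to zero uniformly. If $B$ is hyperbolic, the images under $L$ of its stable and unstable subspaces therefore form a hyperbolic splitting for $B'$. This proves Theorem 4. \done

\end{document}
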